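# Translates of positive entropy measures on $\mathrm{SL}_3(\mathbb R)/\mathrm{SL}_3(\mathbb Z)$ and the inhomogeneous Littlewood problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mu$ be a probability measure on the space of unimodular lattices in $\mathbb R^3$ that is invariant and ergodic under a diagonal flow and has positive entropy. We prove that its translates by any other diagonal flow equidistribute on average, unless that flow contracts a coordinate line or plane which is rational for $\mu$-almost every lattice. This answers questions of Einsiedler, Fishman and Shapira, and of Shi, and it locates all the entropy of proper closed sets invariant under the diagonal group. It also shows that the badly approximable pairs violating the inhomogeneous Littlewood conjecture form a set of Hausdorff dimension zero.

The proof combines the leafwise averaging method of Aka and Gonen Cohen with balancing identities for height functions.

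## 1. Introduction

Let $X=\mathrm{SL}_3(\mathbb R)/\mathrm{SL}_3(\mathbb Z)$, let $m_X$ be its Haar probability measure, and let $A$ be the group of positive diagonal matrices. Einsiedler, Katok and Lindenstrauss [EKL, Corollary 1.4] proved that $m_X$ is the only $A$-invariant ergodic probability measure having positive entropy for some element of $A$.

In applications one usually starts with less, namely a measure invariant under a single flow in $A$. Averaging its translates gives an $A$-invariant limit, but this limit might be zero. The difficulty does not arise for Littlewood's conjecture, where all relevant orbits are bounded. It is the main obstacle in problems about dense orbits.

**Question.** *Let $\mu$ be an ergodic measure of positive entropy for one diagonal flow on $X$. Do its translates by a second diagonal flow equidistribute on average? In particular, can mass escape?*

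On the circle the corresponding statement is a theorem of Johnson and Rudolph [JR], and Einsiedler [E, §9] asked for homogeneous versions of it. For measures on $X$ coming from toral automorphisms, the question was left open in [EFS, Remarks 1.12(2)] and [Shi, Remark 1.5]. We answer it for all diagonal flows on $X$.

### 1.1. Non-escape of mass and equidistribution

Put $G=\mathrm{SL}_3(\mathbb R)$ and $\mathfrak a=\{\mathbf c\in\mathbb R^3:c_1+c_2+c_3=0\}$, and write $\exp(\mathbf c)=\operatorname{diag}(e^{c_1},e^{c_2},e^{c_3})$. Fix $\mathbf r\in\mathfrak a\setminus\{0\}$. After permuting coordinates we may assume $r_1\ge r_2\ge r_3$, so that $r_1>0>r_3$. Set
$$\mathbf b=(-1,2,-1),\qquad a_t=\exp(t\mathbf r),\qquad b_s=\exp(s\mathbf b).$$
The vectors $\mathbf r$ and $\mathbf b$ span $\mathfrak a$.

We regard $x\in X$ as a lattice and write $x^*$ for its dual. Let
$$X_+=\{x:x^*\cap\mathbb Re_2\ne0\},\qquad X_-=\{x:x\cap\mathbb Re_2\neq0\}.$$
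Thus $x\in X_+$ exactly when $x$ meets the plane $W=\mathbb Re_1+\mathbb Re_3$ in a group of rank two. Both sets are $A$-invariant, and for $x\in X_\pm$ the lattice $b_sx$ diverges as $s\to\pm\infty$. If $r_2\neq0$, Poincaré recurrence shows that both sets are null for every $a_t$-invariant probability measure.

**Theorem 1.1 (Non-escape of mass).** *Let $\mu$ be an $a_t$-invariant ergodic probability measure with $h_\mu(a_1)>0$ and $\mu(X_+)=0$. Then every weak-$*$ limit of*
$$\nu_S=\frac1S\int_0^S(b_s)_*\mu\,ds\qquad(S\to\infty)$$
*is a probability measure.*

**Theorem 1.2 (Equidistribution).** *Let $\mu$ be an $a_t$-invariant ergodic probability measure with $h_\mu(a_1)>0$. Let $g_s=\exp(s(\lambda\mathbf b+\lambda'\mathbf r))$ with $\lambda\ne0$, and let $\epsilon$ be the sign of $\lambda$. If $\mu(X_\epsilon)>0$, then $r_2=0$ and $(g_s)_*\mu\to0$ as $s\to\infty$. Otherwise:*

1. *$\frac1S\int_0^S(g_s)_*\mu\,ds\to m_X$;*
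2. *$(g_s)_*\mu\to m_X$ as $s\to\infty$ in a set of density one;*
3. *the orbit $\{g_sx:s\ge0\}$ is dense for $\mu$-almost every $x$.*

Positive entropy is needed, as measures on compact $A$-orbits show.

The known inequalities between entropy and mass [EK, KKLM] retain mass only when the entropy is large, and sequences of measures of large entropy can escape completely [Ka]. Kleinbock and Wu [KWu] proved that the points with a bounded orbit under one regular diagonal flow and a dense orbit under another have full Hausdorff dimension in $X$; see [BET] for compact spaces. The first result of the above kind for arbitrarily small entropy that we know of is due to Aka and Gonen Cohen [AGC]. It concerns Hecke neighbours on $\mathrm{SL}_2(\mathbb R)/\mathrm{SL}_2(\mathbb Z)$, and our proof builds on it.

### 1.2. Closed invariant sets and toral automorphisms

Let $H\cong\mathrm{GL}_2(\mathbb R)$ be the subgroup preserving both $\mathbb Re_2$ and $W$. A conjecture of Margulis predicted that every $A$-orbit in $X$ is dense, closed, or contained in a closed orbit of one of the three block subgroups conjugate to $H$. Shapira [Sha] found counterexamples. The next statement shows that their closures carry no entropy away from these closed orbits. No compactness is assumed.

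**Corollary 1.3.** *Let $F\subsetneq X$ be closed and $A$-invariant. If $F$ supports an $a_t$-invariant ergodic probability measure $\mu$ with $h_\mu(a_1)>0$, then $r_2=0$ and $\mu$ is supported on a closed $H$-orbit.*

For $\xi\in\mathbb R^2$ put
$$u(\xi)=\begin{pmatrix}I_2&\xi\\0&1\end{pmatrix},\qquad x_\xi=u(\xi)\mathbb Z^3.$$

**Corollary 1.4.** *Let $\sigma$ be an ergodic probability measure of positive entropy for a hyperbolic automorphism of $\mathbb R^2/\mathbb Z^2$, and let $d_t=\operatorname{diag}(e^t,e^t,e^{-2t})$. Then*
$$\frac1T\int_0^T\!\!\int\delta_{d_tx_\xi}\,d\sigma(\xi)\,dt\longrightarrow m_X .$$
*For $\sigma$-almost every $\xi$ the forward $d_t$-orbit of $x_\xi$ is dense, and hence $\xi$ is not Dirichlet improvable.*

Density was obtained in [EFS] under the hypothesis that no mass escapes. Shi [Shi] proved that every limit is a multiple of $m_X$, possibly zero. He deduced the last assertion when the entropy exceeds two thirds of its maximum.

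### 1.3. Applications to the inhomogeneous Littlewood problem

Consider the following property of $\xi\in\mathbb R^2$, where $\langle\cdot\rangle$ is the distance to $\mathbb Z$:
$$\liminf_{|q|\to\infty}|q|\,\langle q\xi_1-\theta_1\rangle\langle q\xi_2-\theta_2\rangle=0\quad\text{for all }\theta_1,\theta_2\in\mathbb R.\tag{1.1}$$
Solving a problem of Cassels, Shapira [Sha] proved (1.1) for almost every $\xi$. He also showed that it fails on rational lines.

The inhomogeneous Littlewood conjecture ([Bu, Problem 24], [CJ, Conjecture 1.3]) asserted that there are no other exceptions. Moshchevitin [Mo] recently disproved it with a pair of Liouville numbers. Kim [Ki] showed that the full set of exceptions has Hausdorff dimension one. We show that, away from the cusp, it is as small as the exceptional set in [EKL].

Put $A^+=\{\exp(\mathbf c):c_1,c_2\ge0\}$. Call a forward trajectory *non-escaping* if, for each $\varepsilon>0$, the set of times it spends outside some compact set has upper density at most $\varepsilon$. Bounded trajectories are non-escaping.

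**Theorem 1.5.**

1. *Suppose that $r_2>0$. The set of $\xi\in\mathbb R^2$ for which $(a_tx_\xi)_{t\ge0}$ is non-escaping and $A^+x_\xi$ is not dense has Hausdorff dimension zero.*
2. *Suppose that the trajectory $\operatorname{diag}(e^t,e^{-t})\left(\begin{smallmatrix}1&\alpha\\0&1\end{smallmatrix}\right)\mathbb Z^2$ is non-escaping in $\mathrm{SL}_2(\mathbb R)/\mathrm{SL}_2(\mathbb Z)$. The set of $\beta\in\mathbb R$ for which $A^+x_{(\alpha,\beta)}$ is not dense has Hausdorff dimension zero.*

Density of $Ax_\xi$ implies (1.1) by [Sha, Corollaries 4.6 and 4.8]. Badly approximable vectors correspond to bounded trajectories, so we obtain the following.

**Corollary 1.6.** *The badly approximable vectors $\xi\in\mathbb R^2$ that fail (1.1) form a set of Hausdorff dimension zero. The same holds for any fixed positive weights. For every badly approximable number $\alpha$, the pair $(\alpha,\beta)$ satisfies (1.1) for all $\beta$ outside a set of Hausdorff dimension zero.*

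Rational lines show that the non-escape hypotheses cannot be dropped. We do not determine the dimension of the set of all exceptions lying off rational lines.

### 1.4. Overview of the argument and organization of the paper

The key idea comes from [AGC]. One couples each translate with $\mu$ itself and perturbs it using the leafwise measures of $\mu$. Because the first marginal is fixed, the perturbation survives in weak limits on a compactification. A boundary point moved by the perturbation can then carry no mass. Proposition 2.4 and the entropy argument in Section 3.1 adapt this idea.

Two new difficulties appear. First, $b_s$ distorts the leafwise measures. We compensate with $a_t$, and only one root direction survives from each horospherical subgroup. Second, these two directions may have common fixed points on the boundary, which is not the case for $\mathrm{SL}_2$.

We exclude the remaining boundary points by differentiating height functions along $a_t$ and $b_s$. When $r_2=0$ we also apply the averaging argument to a blow-up of one boundary point. One configuration of roots requires a separate Borel–Cantelli argument.

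Section 2 proves Theorem 1.1, and Section 3 proves the other results.

## 2. Non-escape of mass

Throughout this section $\mu$ is as in Theorem 1.1. All but countably many time-$t$ maps of an ergodic flow are ergodic, so after rescaling $\mathbf r$ we assume that $a_1$ is ergodic.

### 2.1. Heights and a compactification

We use the Euclidean norm. For $g\in G$ put $g^*=(g^{\mathsf T})^{-1}$ and $|g|=\log\max(\|g\|,\|g^{-1}\|)$, so that $(gx)^*=g^*x^*$. Define the heights and gaps
$$h_1(x)=-\log\min_{v\in x\setminus0}\|v\|,\quad h_2(x)=h_1(x^*),\quad \gamma_1=2h_1-h_2,\quad\gamma_2=2h_2-h_1 .$$
By Minkowski's theorem all four functions are bounded below by a constant $-C_0$. By Mahler's criterion, $x\to\infty$ if and only if $\max(\gamma_1,\gamma_2)\to\infty$. Also $|h_i(gx)-h_i(x)|\le|g|$.

The cross product of two vectors of $x$ lies in $x^*$, and conversely. Hence
$$\|v\|\|v'\|\ge e^{-h_2(x)},\qquad\|w\|\|w'\|\ge e^{-h_1(x)}\tag{2.1}$$
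for linearly independent $v,v'\in x$ and linearly independent $w,w'\in x^*$. So a vector of $x$ that is not proportional to a given shortest vector is at least $e^{\gamma_1(x)}$ times as long. Consequently:

$(*)$ If $\gamma_1(x)>2|g|$, then the shortest vector of $x$ is unique up to sign, and $g$ maps it to the unique shortest vector of $gx$. The same holds for $\gamma_2$, $x^*$ and $g^*$.

Choose shortest vectors $v\in x$ and $w\in x^*$ in a Borel way, and put
$$p_1(x)=[v]\in\mathbb P^2,\qquad p_2(x)=[w]\in\mathbb P^2,\qquad p_3(x)=[w_1:w_3]\in\mathbb P^1 .$$
The last formula makes sense off $X_+$; on $X_+$ set $p_3=[1:1]$. These functions define a Borel map
$$\iota=(\mathrm{id},\gamma_1,\gamma_2,p_1,p_2,p_3):X\to(X\cup\{\infty\})\times[-C_0,\infty]^2\times\mathbb P^2\times\mathbb P^2\times\mathbb P^1 .$$
Let $Z$ be the closure of its image, a compact metrisable space. We denote the first coordinate of $z\in Z$ by $x(z)$ and keep the names of the others. Then $x(z)=\infty$ exactly when some $\gamma_i(z)=\infty$.

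Let $\mathcal R\subset G\times Z\times Z$ be the closure of the set of triples $(g,\iota(y),\iota(gy))$. Let $\mathcal R_W$ be the closure of the set of those with $gW=W$ and $y\notin X_+$. The following is immediate from $(*)$.

**Lemma 2.1.** *Let $(g,z,z')\in\mathcal R$. Then $x(z')=gx(z)$, and $\gamma_i(z')=\infty$ if and only if $\gamma_i(z)=\infty$. Moreover:*

- *if $\gamma_1(z)=\infty$, then $p_1(z')=gp_1(z)$;*
- *if $\gamma_2(z)=\infty$, then $p_2(z')=g^*p_2(z)$;*
- *if $\gamma_2(z)=\infty$ and $(g,z,z')\in\mathcal R_W$, then $p_3(z')=(g|_W)^*p_3(z)$.*

Fix a sequence $S\to\infty$ along which $\iota_*\nu_S$ converges to a probability measure $\bar\nu$ on $Z$. All limits in $S$ are taken along this sequence or a subsequence. Along it, $\nu_S$ converges to the restriction $\nu$ of $x_*\bar\nu$ to $X$. Let $\rho_1$ be the image of $\bar\nu|_{\{\gamma_1=\infty\}}$ under $p_1$. Let $\rho_2,\rho_3$ be the images of $\bar\nu|_{\{\gamma_2=\infty\}}$ under $p_2,p_3$.

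**Lemma 2.2.** *The measure $\nu$ is $A$-invariant, and $\rho_1,\rho_2,\rho_3$ are supported on coordinate points.*

*Proof.* For $g\in A$, the measure $g_*\nu_S-\nu_S$ tends to zero in total variation. So any limit of $(\iota,\iota\circ g)_*\nu_S$ has both marginals equal to $\bar\nu$. It is supported on pairs with $(g,z,z')\in\mathcal R_W$, because $\nu_S(X_+)=0$. By Lemma 2.1, all four measures are invariant under the respective actions of $A$. On these projective spaces only the coordinate points are recurrent under a regular element of $A$. ∎

Define
$$L_i=\{\gamma_1=\infty,\ p_1=[e_i]\},\qquad N_i=\{\gamma_2=\infty,\ p_2=[e_i]\},$$
$$\ell_i=\bar\nu(L_i),\quad n_i=\bar\nu(N_i),\quad\ell_i'=\bar\nu(L_i\cap\{\gamma_2<\infty\}),\quad n_i'=\bar\nu(N_i\cap\{\gamma_1<\infty\}).$$
To prove Theorem 1.1 we must show that all $\ell_i$ and $n_i$ vanish.

### 2.2. Leafwise measures

Let $U^+$ and $U^-$ be the unstable and stable horospherical subgroups of $a_1$. Their off-diagonal entries $u_{ij}$ are indexed by the pairs with $r_i>r_j$ and $r_i<r_j$, respectively. Write $u^{ij}(\tau)=I+\tau E_{ij}$.

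An $a_t$-invariant probability measure $\mu$ has leafwise measures $\mu_x^\pm$ on $U^\pm$. They are Radon measures, defined up to scalars for almost every $x$, with the identity in their supports. We use the following properties [EL, §§6–7, especially Theorems 6.3 and 7.6].

- **(L1)** The conditional measures of $\mu$ on the plaques of a $U^\pm$-flow box are the normalised restrictions of the $\mu_x^\pm$. If $N$ is $\mu$-null, then $\mu_x^\pm\{u:ux\in N\}=0$ for almost every $x$.
- **(L2)** For each $t$ and almost every $x$, the measure $\mu^\pm_{a_tx}$ is proportional to the image of $\mu_x^\pm$ under $u\mapsto a_tua_{-t}$.
- **(L3)** For either sign, $h_\mu(a_1)=0$ if and only if $\mu_x^\pm$ is almost surely a point mass. In that case there is a conull Borel set $Y$ such that $y,uy\in Y$ and $u\in U^\pm$ imply $u=I$.

Let $B^\pm\subset U^\pm$ be the set where all off-diagonal entries have modulus less than one. Let $\kappa_x^\pm$ be the normalised restriction of $\mu_x^\pm$ to $B^\pm$. Call a pair $(i,j)$ indexing an entry of $U^\pm$ *active* if $\kappa_x^\pm\{u_{ij}\ne0\}>0$ for almost every $x$.

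**Lemma 2.3.** *If a pair $(i,j)$ indexing an entry of $U^\pm$ is not active, then $\mu_x^\pm\{u_{ij}\ne0\}=0$ almost surely. Each of $U^+$ and $U^-$ has an active pair.*

*Proof.* Consider $U^+$; the case of $U^-$ is the same with time reversed. Let $N=\{x:\kappa^+_x\{u_{ij}\ne0\}=0\}$. By (L2), $a_1N\subset N$ up to a null set, so $N$ is null or conull. If it is conull, applying this to $a_{-k}x$ shows that $\mu_x^+$ gives no mass to $\{u_{ij}\neq0\}\cap a_kB^+a_{-k}$ for any $k\geq0$. These boxes exhaust $U^+$. The second assertion follows from (L3). ∎

The two *leading pairs* are the first active pairs in the lists
$$(2,3),\ (1,3),\ (1,2)\qquad\text{and}\qquad(2,1),\ (3,1),\ (3,2).$$
Pairs with $r_i=r_j$ are omitted. Along each list, the ratio $(b_i-b_j)/|r_i-r_j|$ formed from the coordinates of $\mathbf b$ and $\mathbf r$ is successively positive, zero and negative.

### 2.3. Averaging in the limit

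**Proposition 2.4.** *Let $(i,j)$ be a leading pair. There is a random triple $(\tau,z,z')\in\mathbb R\times Z\times Z$ such that:*

1. *$z$ has law $\bar\nu$, and the law of $z'$ is absolutely continuous with respect to $\bar\nu$;*
2. *$(u^{ij}(\tau),z,z')\in\mathcal R$ almost surely, and this triple lies in $\mathcal R_W$ if $(i,j)$ is $(1,3)$ or $(3,1)$;*
3. *$\mathbb P(\tau\ne0\mid z)>0$ almost surely.*

*Proof.* Write $\kappa$ for the kernel $\kappa^\pm$ corresponding to $(i,j)$. Choose $\lambda'$ so that $\mathbf c=\mathbf b+\lambda'\mathbf r$ satisfies $c_i=c_j$, and put $k_s=\exp(s\mathbf c)$. Then $(k_s)_*\mu=(b_s)_*\mu$. By the ordering of the lists, conjugation by $k_s$ contracts every other active entry of $U^\pm$ as $s\to\infty$. Inactive entries vanish almost surely. So for almost every $x$ and $\kappa_x$-almost every $u$,
$$k_suk_s^{-1}\longrightarrow u^{ij}(u_{ij}).\tag{2.2}$$
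If $(i,j)=(1,3)$ then $u_{23}=0$, and if $(i,j)=(3,1)$ then $u_{21}=0$. In both cases $k_suk_s^{-1}$ preserves $W$.

Sample $x$ from $\mu$, then $u$ from $\kappa_x$, and independently $s$ uniformly from $[0,S]$. Let $\mathbb P_S$ be the law of
$$(x,u,z,z')=(x,\ u,\ \iota(k_sx),\ \iota(k_sux)).$$
The law of $(x,u)$ does not depend on $S$ and $Z$ is compact, so a subsequence converges to a probability measure $\mathbb P$. Put $\tau=u_{ij}$. Then $z$ has law $\bar\nu$, and (2) follows from (2.2) because $\mathcal R$ and $\mathcal R_W$ are closed.

For $\phi\in L^1(\mu)$ and $f\in C(Z)$ we have
$$\mathbb E_S[\phi(x)f(z)]\longrightarrow\mathbb E[\phi(x)f(z)].\tag{2.3}$$
Indeed, this holds for $\phi\in C_c(X)$. Since $x$ always has law $\mu$, approximating $\phi$ in $L^1(\mu)$ gives an error that is uniform in $S$.

By (L1), the law of $ux$ has a density $\phi$ with respect to $\mu$. Thus $\mathbb E_S[f(z')]=\mathbb E_S[\phi(x)f(z)]$. By (2.3) the same identity holds for $\mathbb P$, which proves (1).

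Similarly, for bounded continuous $\psi$ we have $\mathbb E_S[\psi(u)f(z)]=\mathbb E_S[\kappa_x(\psi)f(z)]$, and this identity also passes to the limit. Hence
$$\mathbb P(\tau\neq0\mid z)=\mathbb E\big[\kappa_x\{u_{ij}\ne0\}\mid z\big],$$
which is positive because $(i,j)$ is active. ∎

**Corollary 2.5.** *If $(i,j)$ is leading, then $\ell_j=n_i=0$. If $(1,3)$ is leading, then $\rho_3$ is supported on $[0:1]$. If $(3,1)$ is leading, then $\rho_3$ is supported on $[1:0]$.*

*Proof.* On the event $\{z\in L_j,\ \tau\ne0\}$, Lemma 2.1 gives $\gamma_1(z')=\infty$ and $p_1(z')=[e_j+\tau e_i]$. By Lemma 2.2 and Proposition 2.4(1), this event has probability zero. By Proposition 2.4(3), $\ell_j=0$. The other assertions follow in the same way from $u^{ij}(\tau)^*e_i=e_i-\tau e_j$. ∎

### 2.4. Balancing identities

For $\mathbf c\in\mathfrak a$, let $\partial_{\mathbf c}$ denote the right derivative along $\exp(t\mathbf c)$. Suppose that a Borel function $\Phi$ is finite $\nu_S$-almost everywhere and uniformly Lipschitz along $a_t$-orbits. Then
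$$\int\partial_{\mathbf r}\Phi\,d\nu_S=0.\tag{2.4}$$
To see this, note that the integral equals $\int T^{-1}(\Phi\circ a_T-\Phi)\,d\nu_S$ for every $T$. The integrand is bounded, and it tends to zero in measure because $\Phi\circ a_T$ and $\Phi$ have the same law.

Define linear forms on $\mathfrak a$ by
$$D_1(\mathbf c)=\sum_ic_i\big(\tfrac12n_i'-\ell_i\big),\qquad D_2(\mathbf c)=\sum_ic_i\big(n_i-\tfrac12\ell_i'\big).$$

**Lemma 2.6.** *For $k=1,2$ we have $D_k(\mathbf r)=0$ and $D_k(\mathbf b)\ge0$. If $h_1(b_sx)$ and $h_2(b_sx)$ are $o(s)$ for $\mu$-almost every $x$, then $D_k(\mathbf b)=0$.*

*Proof.* We treat $k=1$; the other case is dual. For $R>0$ put
$$\Phi_R=\max\big(h_1,\tfrac12(h_2+R),R\big).$$
The heights extend continuously to $Z$, since $3h_1=2\gamma_1+\gamma_2$ and $3h_2=\gamma_1+2\gamma_2$. Choose $R$ such that the closed set where one of $h_1,h_2,\gamma_1$ equals $R$ is $\bar\nu$-null. This excludes only countably many values.

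Write $q([v])=\sum c_iv_i^2/\|v\|^2$. Outside that closed set,
$$\partial_{\mathbf c}\Phi_R=-q(p_1)\,\mathbf 1_{\{h_1>R,\ \gamma_1>R\}}+\tfrac12q(p_2)\,\mathbf 1_{\{h_2>R,\ \gamma_1<R\}}.$$
Here we used $(*)$, noting that $\gamma_2=(3h_2-\gamma_1)/2>R$ on the second set. The right side is bounded and $\bar\nu$-almost everywhere continuous on $Z$. As $R\to\infty$, the two indicators tend to those of $\{\gamma_1=\infty\}$ and $\{\gamma_1<\infty=\gamma_2\}$. By Lemma 2.2,
$$\lim_{R\to\infty}\lim_S\int\partial_{\mathbf c}\Phi_R\,d\nu_S=D_1(\mathbf c).$$

For $\mathbf c=\mathbf r$ apply (2.4). For $\mathbf c=\mathbf b$ the inner integral equals
$$\int\frac{\Phi_R(b_Sx)-\Phi_R(x)}S\,d\mu(x).$$
The integrand is uniformly bounded and is at least $-\Phi_R(x)/S$. Under the last hypothesis it tends to zero almost everywhere. Both claims about $\mathbf b$ follow. ∎

We call the case in which the leading pairs are $(1,2)$ and $(3,2)$ *exceptional*.

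**Proposition 2.7.** *Outside the exceptional case, all $\ell_i$ and $n_i$ vanish.*

*Proof.* **Step 1: $\ell_1=\ell_3=0$ and $r_2n_2=0$.** If the leading pairs are $(2,3)$ and $(2,1)$, this follows from Corollary 2.5. In every other non-exceptional case, the two leading pairs have different first indices and different second indices. By Corollary 2.5, there are then indices $i,j$ such that only $\ell_i$ and $n_j$ can be non-zero. The equations $D_1(\mathbf r)=D_2(\mathbf r)=0$ read
$$r_i\ell_i=\tfrac12r_jn_j',\qquad r_jn_j=\tfrac12r_i\ell_i'.$$
Thus $|r_i|\ell_i\le\frac12|r_j|n_j\le\frac14|r_i|\ell_i$, so $r_i\ell_i=r_jn_j=0$. Since $r_1,r_3\ne0$, the claim follows.

**Step 2: $n_2=0$.** By Step 1 and Corollary 2.5, we may assume that $r_2=0$ and that neither $(2,3)$ nor $(2,1)$ is leading. Then $(1,3)$ or $(3,1)$ is leading. We treat $(1,3)$; for $(3,1)$ exchange the indices $1$ and $3$ and reverse time.

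For $R>0$ and $x\notin X_+$ put
$$\Psi_R(x)=\max\Big(0,\ \max_{w\in x^*,\ 0<|w_2|\le e^{-R}}\log\frac{|w_2|}{\max(|w_1|,|w_3|)}\Big).$$
Only finitely many $w$ give a positive term, locally uniformly along $a_t$-orbits. The flow $a_t$ fixes $w_2$. Each term therefore has slope $r_1$ while $|w_1|>|w_3|$, and slope $-r_1$ otherwise. So $\partial_{\mathbf r}\Psi_R=\pm r_1$ on $\{\Psi_R>0\}$, and $\partial_{\mathbf r}\Psi_R=0$ almost everywhere on the complement. By (2.4) the two signs carry equal mass. Hence
$$\nu_S\{\Psi_R>0\}\le2\nu_S(E_R),\tag{2.5}$$
where $E_R$ is the set of $x\notin X_+$ whose dual contains a non-zero $w$ with $|w_3|\le|w_1|\le|w_2|\le e^{-R}$.

We claim that $\bigcap_R\overline{\iota(E_R)}$ is $\bar\nu$-null. A point $z$ of this set is a limit of $\iota(x_k)$ with $x_k\in E_k$. Let $w^{(k)}$ be the corresponding dual vectors, so that $h_2(x_k)\to\infty$. A shortest vector of $x_k$ has length at most $e^{C_0}$, and its inner product with $w^{(k)}$ is an integer. So the two are orthogonal for large $k$, and therefore $p_1(z)\ne[e_2]$.

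If $\gamma_1(z)=\infty$, then $z$ lies in a null set by Step 1. Suppose instead that $\gamma_1(z)<\infty$, so that $\gamma_2(z)=\infty$. If $w^{(k)}$ were not proportional to the shortest dual vector for infinitely many $k$, then (2.1) would give $h_1(x_k)-h_2(x_k)\to\infty$ along these $k$. This would force $\gamma_1(z)=\infty$. So $p_3(z)$ is the limit of $[w_1^{(k)}:w_3^{(k)}]$ and differs from $[0:1]$. By Corollary 2.5, $z$ again lies in a null set, which proves the claim.

It follows that $\limsup_S\nu_S(E_R)\to0$ as $R\to\infty$. On the other hand, consider the open subset of $Z$ where $h_2>R$ and $p_2=[w]$ satisfies $|w_2|>\max(|w_1|,|w_3|)$. It contains $N_2$, and $\Psi_R>0$ on its preimage in $X\setminus X_+$. Thus $n_2\le\liminf_S\nu_S\{\Psi_R>0\}$, and (2.5) gives $n_2=0$.

**Step 3.** We now have
$$0\le D_1(\mathbf b)=-2\ell_2-\tfrac12(n_1'+n_3'),\qquad0\le D_2(\mathbf b)=-n_1-n_3-\ell_2'.$$
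So $\ell_2=n_1=n_3=0$. ∎

### 2.5. The exceptional case

Assume now that the leading pairs are $(1,2)$ and $(3,2)$. By Lemma 2.3, $\mu_x^+$ is supported on $\{u^{12}(\tau)\}$ and $\mu_x^-$ on $\{u^{32}(\tau)\}$. We first strengthen Corollary 2.5 to a pointwise statement. The argument is in the spirit of the extremality results for ergodic measures in [DFSU].

**Lemma 2.8.** *For $\mu$-almost every $x$ and every $\eta>0$, the following hold for all large integers $s$ and for $i=1,3$.*

1. *If $\gamma_1(b_sx)>2$, then the shortest vector $v$ of $b_sx$ satisfies $|v_i|\ge e^{-\eta s}|v_2|$.*
2. *If $\gamma_2(b_sx)>2$, then the shortest vector $w$ of $(b_sx)^*$ satisfies $|w_2|\ge e^{-\eta s}|w_i|$.*

*Proof.* It suffices to treat a fixed $\eta\in(0,1)$ and $i=1$. The case $i=3$ is the same, with $U^-$ and reversed time. Write $u_\tau=u^{12}(\tau)$, $I(\varrho)=\{u_\tau:|\tau|<\varrho\}$ and $\chi=r_1-r_2>0$.

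Let $E_s$ be the set of lattices $y$ with $\gamma_1(y)>2$ whose shortest vector has $|v_1|<e^{-\eta s}|v_2|$. For part (2), take instead the set with $\gamma_2(y)>2$ and $|w_2|<e^{-\eta s}|w_1|$. The element $u_\tau$ adds $\tau v_2$ to $v_1$ and subtracts $\tau w_1$ from $w_2$. By $(*)$, in either case
$$y,\ u_\tau y\in E_s\text{ and }|\tau|<1\quad\Longrightarrow\quad|\tau|<2e^{-\eta s}.\tag{2.6}$$
We must show that almost surely $b_sx\notin E_s$ for large $s$.

Let $K_s$ be the set of integers $k$ with $(3-\eta/2)s\le\chi k\le3s$. For $k\in K_s$, conjugation by $b_sa_k$ multiplies $\tau$ by $e^{\chi k-3s}\in[e^{-\eta s/2},1]$. Put
$$f(y)=\min\Big(1,\log\frac{\mu_y^+(I(1))}{\mu_y^+(I(e^{-\chi}))}\Big).$$
By (L2),
$$\mu_y^+(I(e^{-\chi J}))\le\exp\Big(-\sum_{l=0}^{J-1}f(a_ly)\Big)\,\mu_y^+(I(1))\qquad(J\ge1).$$
We have $\int f\,d\mu>0$, since otherwise $\kappa_y^+$ would almost surely be a point mass. Take $J=\lfloor\eta s/4\chi\rfloor$ and apply the ergodic theorem to $a_{-1}$. We obtain $\delta>0$ such that, for almost every $x$, all large $s$ and all $k\in K_s$, the point $y=a_{-k}x$ satisfies
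$$\mu_y^+(I(2e^{-\eta s/2}))\le e^{-\delta s}\mu_y^+(I(1)).\tag{2.7}$$

Choose a $U^+$-flow box of positive measure, so small that the plaque through each of its points $y$ has the form $V_yy$ with $V_y\subset B^+$. For some $c>0$, the set $Y_0$ of its points with $\mu_y^+(V_y)\ge c\,\mu_y^+(I(1))$ has positive measure.

Let $F_{s,k}$ be the set of $y\in Y_0$ that satisfy (2.7) and $b_sa_ky\in E_s$. If $y$ and $u_\tau y$ both lie in $F_{s,k}$ and $|\tau|<1$, then (2.6) gives $|\tau|<2e^{-\eta s/2}$. Since $\mu_y^+$ is supported on $\{u_\tau\}$, (L1) shows that $F_{s,k}$ has conditional measure at most $c^{-1}e^{-\delta s}$ in almost every plaque. Hence
$$\sum_s\sum_{k\in K_s}\mu(F_{s,k})<\infty .$$

By the Borel–Cantelli lemma, almost surely $a_{-k}x\notin F_{s,k}$ for all large $s$ and all $k\in K_s$. By the ergodic theorem, for large $s$ some $k\in K_s$ has $a_{-k}x\in Y_0$. Together with (2.7), this gives $b_sx\notin E_s$. ∎

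**Lemma 2.9.** *For $\mu$-almost every $x$, both $h_1(b_sx)$ and $h_2(b_sx)$ are $o(s)$ as $s\to+\infty$.*

*Proof.* Almost every $x$ lies outside $X_+$, so $x\cap W$ has rank at most one. If the rank is one, the length of a generator tends to infinity under $a_t$ in at least one time direction, because $r_1,r_3\ne0$. By Poincaré recurrence this occurs only on a null set. So we may fix $x\notin X_+$ with $x\cap W=0$ that satisfies Lemma 2.8.

Let $\delta\in(0,1)$ and $\eta=\delta/8$. It suffices to consider integer $s$. For a vector $v$, write $v_\perp=(v_1,v_3)$.

*We first show that $\gamma_2(b_sx)<\delta s$ for large $s$.* Suppose that this fails for some large $s$. Let $w$ be the shortest vector of $(b_sx)^*$, and put
$$w(t)=b_t^*w=(e^tw_1,e^{-2t}w_2,e^tw_3),\qquad\Gamma(t)=-2\log\|w(t)\|-h_1(b_{s+t}x).$$
Since $w_\perp\ne0$, there is a first time $t_0\ge0$ with $\|w_\perp(t_0)\|\ge|w_2(t_0)|$. Put $T=s+t_0$.

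We have $\|w(t_0)\|\le\sqrt2e^{-2t_0}\|w\|$, and $h_1$ increases along $b_t$ at rate at most one. Therefore
$$\Gamma(t_0)\ge\delta s+3t_0-1\ge\delta T-1 .$$
The function $\Gamma$ decreases at rate at most three. Choose an integer $s'$ with
$$T+\delta T/6\le s'\le T+\delta T/6+1,\tag{2.8}$$
and put $t'=s'-s$. Then $\Gamma(t')\ge\delta T/2-4>2$. By (2.1), $w(t')$ is the shortest vector of $(b_{s'}x)^*$, and $\gamma_2(b_{s'}x)=\Gamma(t')>2$. But
$$|w_2(t')|\le e^{-\delta T/2}\|w_\perp(t')\|,$$
whereas $\eta s'\le\delta T/4$. This contradicts Lemma 2.8(2) for one of $i=1,3$. As $\delta$ is arbitrary, $\gamma_2(b_sx)=o(s)$.

*We next show that $h_1(b_sx)<\delta s$ for large $s$.* Suppose that this fails for some large $s$. Let $v$ be a shortest vector of $b_sx$ and put $v(t)=b_tv$. Since $v_2\neq0$, there is a first time $t_0\ge0$ with $|v_2(t_0)|\ge\|v_\perp(t_0)\|$. With $T=s+t_0$ we have $\|v(t_0)\|\le\sqrt2e^{-\delta T}$.

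Choose $s'$ as in (2.8) and put $t'=s'-s$. Since $\|b_t\|=e^{2t}$ for $t\ge0$, we get $\|v(t')\|\le e^{-\delta T/2}$. So at $b_{s'}x$ we have $h_1\ge\delta T/2$ and $\gamma_2=o(T)$. Consequently
$$\gamma_1=\tfrac12(3h_1-\gamma_2)>2,\qquad h_1-h_2=\tfrac12(h_1-\gamma_2)>0 .$$
By (2.1), every vector not proportional to the shortest one has length at least $e^{h_1-h_2}>1$. Thus $v(t')$ is the shortest vector. But $|v_1(t')|\le e^{-\delta T/2}|v_2(t')|$, contradicting Lemma 2.8(1).

Hence $h_1(b_sx)=o(s)$, and the same follows for $h_2=(h_1+\gamma_2)/2$. ∎

*Proof of Theorem 1.1.* By Proposition 2.7, only the exceptional case remains. There Corollary 2.5 gives $\ell_2=n_1=n_3=0$. Lemmas 2.6 and 2.9 give
$$0=D_1(\mathbf b)=\ell_1+\ell_3+n_2',\qquad0=D_2(\mathbf b)=2n_2+\tfrac12(\ell_1'+\ell_3').$$
So all $\ell_i$ and $n_i$ vanish, and $\nu(X)=1$. ∎

## 3. Equidistribution and arithmetic applications

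### 3.1. Equidistribution

*Proof of Theorem 1.2.* Since $\mu$ is $a_t$-invariant, $(g_s)_*\mu=(b_{\lambda s})_*\mu$. If $\mu(X_\epsilon)>0$, then $\mu(X_\epsilon)=1$ by ergodicity, and the assertion follows from the remarks in Section 1.1.

Suppose that $\mu(X_\epsilon)=0$. Let $\omega$ be the linear map exchanging the first and third coordinates. The homeomorphism $x\mapsto\omega x^*$ preserves $m_X$ and exchanges $X_+$ with $X_-$. It replaces $\mathbf r$ by $(-r_3,-r_2,-r_1)$ and $\mathbf b$ by $-\mathbf b$. So we may assume $\lambda>0$.

Let $\nu$ be a limit of $\nu_S$. By Theorem 1.1 and Lemma 2.2, it is an $A$-invariant probability measure. By the theorem of Einsiedler, Katok and Lindenstrauss quoted in the introduction,
$$\nu=p\,m_X+(1-p)\nu_0,\qquad h_{\nu_0}(a_1)=0.$$
Suppose that $p<1$. Let $Y$ be the set of points whose backward $a_t$-orbit equidistributes for $m_X$. This set is invariant under $U^+$ and $a_t$, and $m_X(Y)=1$. Also $\nu_0(Y)=0$, since $\nu_0|_Y$ is a multiple of $m_X$ and $\nu_0$ has zero entropy. By (L3), there is a $\nu_0$-conull Borel set $Y_0\subset X\setminus Y$ in which no two points differ by a non-trivial element of $U^+$.

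Apply Proposition 2.4 to the leading pair $(i,j)$ of $U^+$. On the event $\{x(z)\in Y_0,\ \tau\ne0\}$, the point $x(z')=u^{ij}(\tau)x(z)$ lies in neither $Y$ nor $Y_0$. The complement of $Y\cup Y_0$ is $\nu$-null, so this event has probability zero. By Proposition 2.4(3), $\nu(Y_0)=0$, a contradiction. This proves (1).

For (2) we use the standard convexity argument, as in [AGC]. Consider the law of $(g_s)_*\mu$, with $s$ uniform in $[0,S]$, on the compact convex set of $a_t$-invariant measures of mass at most one. By (1), every limit of these laws has barycentre $m_X$. This is an extreme point, so the limit is $\delta_{m_X}$. Convergence in density follows, and it is equivalent to (2).

For (3), let $O$ be non-empty and open, and let $E=\{x:g_sx\notin O\text{ for all }s\ge0\}$. Consider a limit of $\frac1S\int_0^S(g_s)_*(\mu|_E)\,ds$. By (1), it has mass $\mu(E)$ and is dominated by $m_X$. It is $g_s$-invariant, so by ergodicity it equals $\mu(E)m_X$. It also vanishes on $O$, whence $\mu(E)=0$. Now let $O$ run through a countable base. ∎

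### 3.2. Closed invariant sets and toral automorphisms

*Proof of Corollary 1.3.* All translates $(b_s)_*\mu$ are supported on $F$, so their averages cannot converge to $m_X$ in either direction. By Theorem 1.2 and ergodicity, $r_2=0$ and $\mu(X_+\cap X_-)=1$.

A lattice $g\mathbb Z^3$ lies in $X_+\cap X_-$ exactly when the line $g^{-1}\mathbb Re_2$ and the plane $g^{-1}W$ are rational. There are countably many such pairs, and each determines one $H$-orbit. That orbit is closed, because $g^{-1}Hg$ is a reductive group defined over $\mathbb Q$. By ergodicity, one of these orbits has full measure. ∎

*Proof of Corollary 1.4.* Let $M\in\mathrm{GL}_2(\mathbb Z)$ be the automorphism. Replacing $M$ by $M^2$, and $\sigma$ by its at most two ergodic components, we may assume that the eigenvalues are $e^{\pm l}$ with $l>0$. We have $\operatorname{diag}(M,1)x_\xi=x_{M\xi}$.

Take $\mathbf r=(l,0,-l)$. Choose $g\in G$ mapping $e_3$ to $e_2$, and the expanding and contracting eigenlines of $M$ to $\mathbb Re_1$ and $\mathbb Re_3$. Then
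$$g\operatorname{diag}(M,1)g^{-1}=a_1,\qquad gd_tg^{-1}=b_{-t}.$$
Let $\mu_0$ be the image of $\sigma$ under $\xi\mapsto gx_\xi$, and put $\mu=\int_0^1(a_t)_*\mu_0\,dt$. This measure is ergodic for the flow $a_t$ and has positive entropy. We have $gx_\xi\in X_-$ only for rational $\xi$, and $\sigma$ has no atoms. So $\mu(X_-)=0$.

Let $\nu_0$ be any limit of $\frac1S\int_0^S(b_{-s})_*\mu_0\,ds$. It is $a_1$-invariant, and Theorem 1.2 gives $\int_0^1(a_t)_*\nu_0\,dt=m_X$. Since $m_X$ is ergodic for $a_1$, we get $\nu_0=m_X$. Translating by $g^{-1}$ proves the equidistribution statement.

Density follows exactly as in the proof of Theorem 1.2(3). Finally, the trajectory of a Dirichlet improvable vector eventually avoids a non-empty open set [KWe, Proposition 2.1], so it is not dense. ∎

### 3.3. From dimension to entropy

*Proof of Theorem 1.5.* In case (2) take $\mathbf r=(1,0,-1)$. Let $X^0$ be the closed $a_t$-invariant set of lattices containing $e_2$ as a primitive vector. Projection along $e_2$ defines a proper equivariant map
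$$\pi:X^0\to\mathrm{SL}_2(\mathbb R)/\mathrm{SL}_2(\mathbb Z)$$
whose fibres are two-tori. All the points $x_{(\alpha,\beta)}$ lie in one fibre, so their trajectories are non-escaping.

In either case, fix a non-empty open set $O\subset X$. Let $E$ be the Borel set of $\xi\in[0,1]^2$ with non-escaping trajectory and $A^+x_\xi\cap O=\emptyset$. In case (2), assume $\alpha\in[0,1]$ and require also $\xi_1=\alpha$. Since $X$ has a countable base, it suffices to show that $\dim_HE=0$.

Suppose otherwise. By Frostman's lemma, $E$ carries a probability measure $\sigma$ giving mass $O(\varrho^\delta)$ to every ball of radius $\varrho$, for some $\delta>0$. Let $\tilde\sigma$ be its image in $X$, and let $\theta$ be a subsequential limit of
$$\theta_N=\frac1N\sum_{k=0}^{N-1}(a_k)_*\tilde\sigma .$$
By non-escape and Fatou's lemma, $\theta$ is an $a_1$-invariant probability measure.

**Step 1: $h_\theta(a_1)>0$ in case (1), and $h_\theta(a_1)>h_{\pi_*\theta}(a_1)$ in case (2).** We use a standard covering argument; compare [LSS]. Put $\chi_i=r_i-r_3$, so that $\chi_1\ge\chi_2>0$. Put $C=\lceil e^{\chi_1}\rceil\lceil e^{\chi_2}\rceil$.

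Choose a compact set $K$ with $\theta$-null boundary such that
$$c:=\delta\chi_2-\theta(X\setminus K)\log C>0 .$$
Choose $\varrho>0$ such that $u(\zeta)y\neq y$ whenever $y\in K$ and $0<\|\zeta\|_\infty\le e^{\chi_1}\varrho$. By compactness, $K$ has a finite partition into sets with $\theta$-null boundaries that has the following property. If $y$ and $u(\zeta)y$ lie in the same set and $\|\zeta\|_\infty\le e^{\chi_1}\varrho$, then $\|\zeta\|_\infty\le\varrho$. Add $X\setminus K$ to obtain a partition $\mathcal P$ of $X$, and write $\mathcal P^N=\bigvee_{k<N}a_{-k}\mathcal P$.

Call a subset of $\mathbb R^2$ *$k$-small* if its projection to the $i$-th axis has diameter at most $\varrho e^{-\chi_ik}$, for $i=1,2$. A $(k-1)$-small set is a union of at most $C$ sets that are $k$-small. It is already $k$-small if its image under $\xi\mapsto a_kx_\xi$ lies in one atom contained in $K$.

Consider an atom $P$ of $\mathcal P^N$ whose itinerary visits $X\setminus K$ exactly $j$ times. By induction, $\{\xi\in[0,1]^2:x_\xi\in P\}$ is covered by $O_\varrho(C^j)$ sets that are $(N-1)$-small. So $\tilde\sigma(P)=O_\varrho(C^je^{-\delta\chi_2N})$, and therefore
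$$\frac1NH_{\tilde\sigma}(\mathcal P^N)\ge\delta\chi_2-\theta_N(X\setminus K)\log C-o(1).$$
The right side tends to $c$ along our subsequence.

In case (1), let $\mathcal Q$ be the trivial partition. In case (2), let it be the pullback under $\pi$ of any finite partition with $\pi_*\theta$-null boundaries. In both cases $\tilde\sigma$ is carried by one atom of $\mathcal Q^N$. Subadditivity and concavity of conditional entropy, as in the proof of the variational principle [W, Theorem 8.6], give for each $m$
$$\frac1NH_{\tilde\sigma}(\mathcal P^N)=\frac1NH_{\tilde\sigma}(\mathcal P^N\mid\mathcal Q^N)\le\frac1mH_{\theta_N}(\mathcal P^m\mid\mathcal Q^m)+O(m/N).$$
Letting $N\to\infty$ and then $m\to\infty$, we obtain $h_\theta(a_1)\ge h_\theta(a_1,\mathcal Q)+c$. Taking the supremum over $\mathcal Q$ completes Step 1.

**Step 2: the contradiction.** Put $\theta'=\int_0^1(a_t)_*\theta\,dt$. For fixed $s\geq0$ we have $b_sa_t\in A^+$ once $t\ge s/r_1$. Hence $\theta'$ gives no mass to the open set $O'=\bigcup_{s\ge0}b_{-s}O$.

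The entropies in Step 1 are finite, are the same for $\theta'$ as for $\theta$, and are averages over ergodic components. So $\theta'$ has an $a_t$-ergodic component $\mu$ with $\mu(O')=0$ that satisfies the same strict inequality as in Step 1.

In case (1) we have $\mu(X_+)=0$, because $r_2\ne0$. In case (2), the set $X_+$ meets each fibre of $\pi$ in its torsion points. If $\mu(X_+)=1$, then $\mu$ would be a countable-to-one extension of $\pi_*\mu$, and the two would have equal entropy. So again $\mu(X_+)=0$.

By Theorem 1.2, the averages of $(b_s)_*\mu$ converge to $m_X$. This is impossible, since they all vanish on $O$. ∎
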